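\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}

\title{Double solids, genus one fibrations and Artin--Mumford torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper determines all groups which occur as the torsion of $H^3(\widetilde X,\ZZ)$, where $\widetilde X$ is a resolution of a nodal Fano threefold. They are the seven abelian groups of order at most $6$, and each of them occurs for a sextic double solid. On a sextic double solid, torsion of order $2,3,4,5,6$ first appears with $31,42,47,50,52$ nodes respectively.

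The bounds come from Mori theory applied to twists of a genus one fibration. The examples are partial smoothings of the double solid branched along the Barth sextic.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to find all values of the Artin--Mumford invariant
$$\Br(\widetilde X)\cong\Tors H^3(\widetilde X,\ZZ)$$
on resolutions of nodal Fano threefolds. The starting point is the theorem of Iliev, Katzarkov and Przyjalkowski \cite{IKP} that a certain sextic double solid with $35$ nodes has a class of order two in this group. Beauville \cite{Be2} gave another example, and Kuznetsova \cite{Ku} showed that all nodal sextic double solids with $2$-torsion lie in four determinantal families.

We prove that \emph{a finite abelian group is the Artin--Mumford invariant of a nodal Fano threefold if and only if its order is at most six} (Theorem~\ref{fano}). All these groups occur for sextic double solids, and the least number of nodes needed is as follows.
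$$
\begin{array}{c|cccccc}
\Br(\widetilde X)&\ZZ/2&\ZZ/3&\ZZ/4&(\ZZ/2)^2&\ZZ/5&\ZZ/6\\ \hline
\text{nodes}&31&42&47&47&50&52
\end{array}
$$
For factorial sextic double solids with a given group, the possible numbers of nodes are exactly the integers from this minimum to $52$ (Theorems~\ref{bound} and~\ref{exist}). None of these threefolds is stably rational.

The idea is to project from a node. This gives a genus one fibration over $\PP^2$, and a torsion class twists it into another projective threefold of Picard rank two. The second extremal contraction of the twist yields an inequality for the reducible fibres, which we then average over the group.

Section 2 collects facts on nodal threefolds. Section 3 proves the bounds for sextic double solids, Section 4 constructs the examples, and Section 5 treats the remaining Fano threefolds.

\medskip

We work over $\CC$. A threefold is \emph{nodal} if its singular points, if any, are ordinary double points. We write $\widetilde X$ for the blowup of the nodes and $\widehat X$ for a small resolution. The latter is a Moishezon manifold, which we also regard as an algebraic space.

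\section{Nodal Fano threefolds and their Brauer groups}

\subsection{Exceptional curves and partial smoothings}
Let $X$ be a nodal Fano threefold with set of nodes $\Sigma$. Let $C_p\subset\widehat X$ be the curve over $p\in\Sigma$, and put
$$M(X)=\langle\, [C_p]:p\in\Sigma\,\rangle\subset H_2(\widehat X,\ZZ).$$
One has $H^2(X,T_X)=0$, see \cite[\S4]{Fr} and \cite{Na}. Hence for each $T\subset\Sigma$ there is a small deformation $X_T$ in which exactly the nodes of $T$ are smoothed. It has the same Picard group as $X$. We also use that smooth Fano threefolds have torsion-free homology, a consequence of their classification.

\begin{lemma}\label{M}
\begin{enumerate}
\item $\Br(\widetilde X)\cong\Tors M(X)$ and $\rk M(X)=\rk\Cl(X)-\rk\Pic(X)$. The threefold $X$ is factorial if and only if $M(X)$ is finite.
\item $M(X_T)\cong M(X)/\langle [C_p]:p\in T\rangle$.
\item For some $T$ the threefold $X_T$ is factorial and $\Br(\widetilde X)$ is isomorphic to a subgroup of $\Br(\widetilde X_T)$.
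\end{enumerate}
\end{lemma}

\begin{proof}
Up to homotopy, contracting $C_p$ attaches a $3$-cell, while passing from a smoothing to the nodal fibre attaches $4$-cells. Therefore
$$H_2(\widehat X_T,\ZZ)=H_2(\widehat X,\ZZ)/\langle[C_p]:p\in T\rangle.$$
This gives (2). For $T=\Sigma$ it shows that $H_2(\widehat X,\ZZ)/M(X)$ is torsion-free, so
$$\Tors H^3(\widetilde X,\ZZ)\cong\Tors H_2(\widetilde X,\ZZ)\cong\Tors H_2(\widehat X,\ZZ)=\Tors M(X).$$
Moreover $\Cl(X)=H^2(\widehat X,\ZZ)$, and the Cartier classes are those which vanish on all $C_p$. This proves (1). For (3), choose $T$ so that its curves form a basis of $M(X)\otimes\QQ$.
\end{proof}

\subsection{Extremal contractions}\label{mori}
Let $Y$ be a factorial nodal projective threefold and $\varphi\colon Y\to V$ the contraction of a $K_Y$-negative extremal ray, with $\dim V>0$. By the theorem of Mori and Cutkosky \cite{Cu}, one of the following holds.
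\begin{itemize}
\item $\varphi$ is a del Pezzo fibration over a smooth curve, or a conic bundle over a smooth surface.
\item $\varphi$ is the blowup of an integral, locally complete intersection curve in the smooth locus of $V$.
\item $\varphi$ contracts a divisor $E$ to a point. Here $E$ is a plane with normal bundle $\cO(-1)$ or $\cO(-2)$, or an irreducible quadric with normal bundle $\cO(-1)$.
\end{itemize}
If $V$ is a nodal Fano threefold with $\Pic(V)=\ZZ B$, $-K_V=rB$ and $B^3=d>0$, then smoothing and Iskovskikh's classification give
\begin{equation}\label{list}
(r,d)=(4,1),\ (3,2),\qquad r=2,\ d\le5,\qquad\text{or}\qquad r=1,\ d\le22.
\end{equation}

\section{Bounds for the torsion of a sextic double solid}

\subsection{Determinantal double solids and higher torsion}
Artin and Mumford \cite{AM} found $2$-torsion on a quartic double solid with $10$ nodes, and Endrass \cite{En} related $2$-torsion on double solids to even sets of nodes. The four sextic families of \cite{Ku} come from even sets of $31$, $32$, $35$ and $40$ nodes. They include the examples of \cite{IKP} and \cite{Be2}. Even sets detect only classes of order two, so we use a different method to control the whole group. Put
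$$(\nu_1,\dots,\nu_6)=(0,\,31,\,42,\,47,\,50,\,52).$$

\begin{theorem}\label{bound}
Let $X$ be a nodal sextic double solid with $\nu$ nodes, and let $b=|\Br(\widetilde X)|$. Then $b\le6$ and $\nu\ge\nu_b$. If $X$ is factorial, then $\nu\le52$.
\end{theorem}

Several ingredients have predecessors. The relation between Brauer classes and twists of elliptic threefolds, and the use of minimal models of the twists, come from \cite{DG} and \cite{Gr}. Mori contractions of threefolds with nef anticanonical class are studied in \cite{BP}. Calabi--Yau analogues of formula \eqref{count} below can be found in \cite{PS}.

\subsection{Projection from a node}
Until the end of Subsection~\ref{proofkey}, let $X=\{w^2=f\}$ be a factorial nodal sextic double solid, and let $p=(0:0:0:1)$ be one of its nodes. Write $f=\sum_{i=2}^6f_i(x)t^{6-i}$ and $H=-K_X$. Let $Z$ be the blowup of $X$ at $p$, with exceptional quadric $E_p$. The system $|-K_Z|=|H-E_p|$ defines a morphism $Z\to\PP^2$ with fibres
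$$w^2=q_x(s,t),\qquad q_x=\sum_{i=2}^6f_i(x)s^{i-2}t^{6-i}.$$
For any morphism to $\PP^2$ we denote by $L$ the pullback of a line.

\begin{definition}
A flat genus one fibration $\pi\colon W\to\PP^2$ of a smooth Moishezon threefold is \emph{simple} if $K_W=-L$ and each singular fibre has one of the following forms, in suitable analytic coordinates $s_1,s_2$ on the base.
\begin{itemize}
\item It is irreducible with one node, where $W$ is $uv=s_1$.
\item It is irreducible with one cusp, where $W$ is $v^2=u^3+s_1u+s_2$.
\item It consists of two smooth rational curves meeting at two points, where $W$ is $uv=s_1$ and $uv=s_2$ respectively.
\end{itemize}
\end{definition}

Contracting a component of a reducible fibre gives the node $uv=s_1s_2$. Both small resolutions of this node again have a fibre of the third form.

\begin{lemma}\label{generic}
After a small equisingular deformation of $X$, the fibration $\widehat Z\to\PP^2$ is simple.
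\end{lemma}

\begin{proof}
By \cite[\S3]{Cl}, factoriality means that $\Sigma$ imposes independent conditions on quintics. It follows that the nearby sextics which have a node at $p$ and retain all other nodes form a manifold $\mathcal V$. Its tangent space consists of the sextics $g$ which vanish on $\Sigma$ and are singular at $p$. In the direction $g$ a node $q$ moves with velocity $-\operatorname{Hess}_q(f)^{-1}dg(q)$. The same holds at every point of $\mathcal V$.

Suppose that a line $\ell$ contains three nodes $p,q',q$. Take $g=\lambda u$, where the quintic $u$ vanishes at all nodes except $q$ and the linear form $\lambda$ vanishes on $\ell$. Then $p$ and $q'$ have velocity zero, and the velocities of $q$ fill a plane as $\lambda$ varies. So for general $f\in\mathcal V$ a line through $p$ contains at most one further node.

Let $\ell$ be any line through $p$. We claim that each binary sextic on $\ell$ vanishing doubly on $\Sigma\cap\ell$ is the restriction of a tangent vector $g$ singular on $\Sigma\cap\ell$. Pull the binary sextic back by a linear projection onto $\ell$, obtaining $g_0$. Choose a plane $\lambda=0$ through $\ell$ containing no other nodes. Then take $g=g_0+\lambda u$, where the quintic $u$ vanishes on $\Sigma\cap\ell$ and equals $-g_0/\lambda$ at the other nodes.

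Thus $(f,x)\mapsto q_x\in\CC^5$ is a submersion wherever the line defined by $x$ contains no second node. By Sard's theorem, for general $f$ the map $x\mapsto q_x$ is transverse there to the stratification of binary quartics by multiplicities of roots. It avoids the zero form and fourth powers, and the other strata give the required local forms.

On a line through a second node, the claim shows that for general $f$ the form $q_x$ has one double and two simple roots. The node of $Z$ is then $uv=s_1s_2$, and its small resolution has a fibre of the third form.
\end{proof}

\subsection{Counting reducible fibres}

\begin{lemma}\label{fibres}
Let $W\to\PP^2$ be simple, with reducible fibres $C_j\cup C_j'$ for $1\le j\le N$. Then $\chi_{\rm top}(W)=2N-216$. If $D$ is a divisor with $m=DL^2>0$ and $k_j=D\cdot C_j$, then
\begin{equation}\label{count}
\sum_{j=1}^N k_j(m-k_j)=21m^2-m\,c_2(W)D+12D^2L.
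\end{equation}
\end{lemma}

\begin{proof}
The Hodge bundle $\pi_*\omega_{W/\PP^2}$ is $\cO(2)$. So the discriminant $\Delta$ has degree $24$, with $8\cdot12=96$ cusps and $N$ nodes. By the local equations, the critical scheme $\Gamma\subset W$ is the normalization of $\Delta$. Hence
$$\chi_{\rm top}(W)=\chi_{\rm top}(\Gamma)+96=-24\cdot21+2(96+N)+96=2N-216.$$
The Porteous formula gives $[\Gamma]=c_2(\Omega_W-\pi^*\Omega_{\PP^2})=c_2(W)+3L^2$.

Let $R$ be the normalization of $W\times_{\PP^2}\Gamma$. It is a smooth conic bundle over $\Gamma$ with $2N$ reducible fibres, one for each branch at a node of $\Delta$. Over a cusp the fibre product is $v^2=(u-r)^2(u+2r)$, whose normalization is smooth over $\Gamma$. Thus $K_{R/\Gamma}^2=-2N$. Also $K_{R/\Gamma}=2L-\widetilde\Gamma$, where the conductor $\widetilde\Gamma$ maps to $\Gamma\subset W$ with degree two.

The class $A=D+\frac m2K_{R/\Gamma}$ on $R$ has degree zero on fibres, and degrees $\pm(k_j-\frac m2)$ on the components of the reducible ones. Computing $A^2$ in two ways, we get
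$$-2\sum_j\Bigl(k_j-\frac m2\Bigr)^2=24D^2L+m(48m-2D\cdot\Gamma)-\frac{m^2N}2 .$$
Substituting the class of $\Gamma$ gives \eqref{count}.
\end{proof}

Assume from now on that $\widehat Z\to\PP^2$ is simple. A smooth sextic double solid has Euler number $-100$, so $\chi_{\rm top}(\widehat X)=2\nu-100=4-b_3(\widehat X)$. The manifold $\widehat Z$ is the blowup of $\widehat X$ along $C_p$, so its Euler number is $2\nu-98$. Therefore
\begin{equation}\label{N}
\nu\le52,\qquad N=\nu+59.
\end{equation}

The class of a fibre maps to $F_p=H^2-[C_p]\in H_2(\widehat X,\ZZ)$. Put
$$G_p=\Hom\bigl(H_2(\widehat X,\ZZ)/\ZZ F_p,\ \QQ/\ZZ\bigr)\subset H^2(\widehat Z,\QQ/\ZZ).$$
Define the even function $\theta$ on $\RR/\ZZ$ by $\theta(t)=t(1-t)$ for $0\le t\le1$. For $y\in G_p$ let
$$y_j=y(C_j)=-y(C'_j),\qquad \sigma(y)=\sum_{j=1}^N\theta(y_j).$$

\begin{proposition}\label{key}
If $y\in G_p$ has order $n$, then $\sigma(y)\ge20(1-n^{-2})$. The inequality is strict for $n\ge3$.
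\end{proposition}

\subsection{Proof of Proposition \ref{key}}\label{proofkey}
We may assume $n\ge2$. We identify $\QQ/\ZZ$ with the group of roots of unity.

\medskip
{\bf Step 1. The torsor.}
Let $K=\CC(\PP^2)$ and let $J$ be the Jacobian of the generic fibre $Z_K$. All but finitely many fibres are integral, so every vertical divisor is a pullback. Hence $\Pic(Z_K)=\Pic(Z)/\ZZ L$ has rank one. It follows that $J(K)$ is torsion, and so $H^1(K,J_{\rm tors})\to H^1(K,J)$ is injective.

Since $y$ vanishes on a fibre, the Hochschild--Serre spectral sequence gives a class $\xi(y)\in H^1(K,J_{\rm tors})$. The homomorphism $\xi$ is injective. Indeed, if $\xi(y)=0$, then $y|_{Z_K}$ comes from $H^2(K,\QQ/\ZZ)=\Br(K)$. That class has no residues, because the fibres in codimension one are geometrically integral. So it lies in $\Br(\PP^2)=0$. By purity $y$ is then a combination of vertical divisors, that is, $y=tL$ with $t\in\QQ/\ZZ$. On a fibre of $E_p\to C_p$ the class $y$ vanishes and $L$ has degree one. Hence $t=0$.

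Let $Y_K$ be the $J$-torsor defined by $\xi(y)$. It has order $n$, so $n$ divides the degree of every divisor on it.

\medskip
{\bf Step 2. Local triviality.}
Let $\mathcal R$ be the henselian local ring at a closed point $s\in\PP^2$, with fraction field $K_s$. By proper base change, a class in $H^2(\widehat Z_{\mathcal R},\QQ/\ZZ)$ is determined by its values on the components of the closed fibre. If that fibre is irreducible, $y$ restricts to zero. If it is $C_j\cup C_j'$, choose sections $P$ and $P'$ through the two components. Then $y$ restricts to $c_1(P-P')\otimes y_j$, and $\xi(y)|_{K_s}$ is, up to sign, the Kummer class of
\begin{equation}\label{kummer}
(P-P')\otimes y_j\in J(K_s)\otimes\QQ/\ZZ\hookrightarrow H^1(K_s,J_{\rm tors}).
\end{equation}
In both cases the torsors $Y_K$ and $Z_K$ are trivial over $K_s$, and we identify them there.

\medskip
{\bf Step 3. A projective model.}
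The relative minimal model program gives a projective $\QQ$-factorial terminal model $\pi\colon Y\to\PP^2$ of $Y_K$ with $K_Y$ relatively nef. Let $D$ be an ample divisor on $Y$, of fibre degree $m$. Birational minimal models are isomorphic in codimension one \cite{Ko}. Thus $Y_{\mathcal R}$ is the Proj of the section ring of the transform of $D$ on $\widehat Z_{\mathcal R}$.

If the closed fibre is irreducible, this transform is ample and $Y_{\mathcal R}\cong\widehat Z_{\mathcal R}$. Otherwise it has degrees $(k,m-k)$ on $C_j,C'_j$. We claim that
\begin{equation}\label{ky}
k/m\equiv\pm y_j\pmod\ZZ.
\end{equation}
The points $z$ with $mz\sim D$ form a $J[m]$-torsor lifting $Y_K$. By the injectivity in Step 1 it represents $\xi(y)$. Over $K_s$ it is the Kummer class of $(D-mP)\otimes\frac1m$, which therefore equals \eqref{kummer} up to sign. Vertical divisors on $\widehat Z_{\mathcal R}$ are principal, so $J(K_s)$ is the group of line bundles on $\widehat Z_{\mathcal R}$ of fibre degree zero. Taking degrees on $C_j$ gives \eqref{ky}.

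If one of the two degrees is negative, say $k<0$, flop that component. The degrees become $(-k,m+k)$, and \eqref{ky} and the local form of the fibration are preserved. After finitely many flops $0\le k\le m$. Then $Y_{\mathcal R}$ is the resulting model, with a component contracted if its degree is zero.

Consequently $Y$ is nodal, hence factorial. The fibration $\widehat Y\to\PP^2$ has the same local forms and the same discriminant as $\widehat Z\to\PP^2$. Its Hodge bundle has degree $\frac1{12}\deg\Delta=2$, so it is simple. From $R^1\pi_*\cO_Y=\cO(-2)$ we get $H^i(\cO_Y)=0$ for $i>0$. Since $\Pic(Y)/\ZZ L=\Pic(Y_K)$ has rank one, $\rho(Y)=2$.

Now let $B$ be any divisor on $Y$ of positive fibre degree, and write $m=BL^2$ and $e=B^2L$. Then $n\mid m$. As $B$ is a rational combination of $D$ and $L$, formulas \eqref{count} and \eqref{ky} give
$$m^2\sigma(y)=21m^2-m\,c_2(\widehat Y)B+12e.$$
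By Riemann--Roch, $c_2(\widehat Y)B=\kappa-m$, where $\kappa=12(\chi(B)-1)-2B^3-3e$. Hence
$$\sigma(y)=20\Bigl(1-\frac1{m^2}\Bigr)+\frac{\Phi}{m^2},\qquad \Phi=2m^2-\kappa m+12e+20.$$
Since $m\ge n\ge2$, it suffices to find $B$ such that $\Phi\ge0$, with $\Phi>0$ if $m\ge3$.

\medskip
{\bf Step 4. The second contraction.}
The class $K_Y=-L$ is not nef, so there is a contraction $\varphi\colon Y\to V$ as in Subsection~\ref{mori}.

If $\varphi$ contracts a divisor $E$ to a point, take $B=E$. Then $\chi(B)=1$, and $(B^3,e,m)$ is $(1,-2,4)$, $(2,-2,2)$ or $(4,-2,1)$. These give $\Phi=12,0,0$, as required.

In the other cases let $B$ be the pullback of the ample generator of $\Pic(V)$. Then $\chi(B)$ can be computed on $V$.

If $\dim V<3$, then $V$ is dominated by a K3 surface in $|L|$, and $H^i(\cO_V)=0$ for $i>0$. As $\rho(V)=1$, it is $\PP^1$ or $\PP^2$. The pair $(\kappa,e)$ is $(12,0)$ or $(18,2)$ respectively, and
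$$\Phi=2m^2-12m+20>0\qquad\text{or}\qquad\Phi=2m^2-18m+44>0.$$

Finally let $\varphi$ be the blowup of a curve $C$, with exceptional divisor $E$. Then $V$ is nodal with $\rho(V)=1$, and $-K_V=\varphi_*L$ is ample. In the notation of \eqref{list} we have $e=rd$, and Riemann--Roch on a smoothing of $V$ gives $\kappa=r^2d+24/r$. Thus
$$
\Phi=\begin{cases}
2m^2-22m+68,&r=4,\\
2m^2-26m+92,&r=3,\\
2(m-d-3)^2+2(1+6d-d^2),&r=2,\\
(12-m)(d-2m)+20,&r=1.
\end{cases}
$$
The first three are positive. For $r=1$ we have $E=B-L$, so
$$d-2m=E^2L=2p_a(C)-2\ge-2.$$
Since $d\le22$, this gives $m\le12$ and $\Phi\ge2m-4$. \qed

\subsection{Proof of Theorem \ref{bound}}
We first average the inequality of Proposition~\ref{key}.

\begin{lemma}\label{average}
If a finite subgroup $G\subset G_p$ is generated by two elements, then $N\ge120(1-1/|G|)$. The inequality is strict if $|G|>4$.
\end{lemma}

\begin{proof}
The mean of $\theta$ on $\frac1n\ZZ/\ZZ$ is $\frac16(1-n^{-2})$. So Proposition~\ref{key} says that
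$$\delta(y):=\sum_{j=1}^N\theta(y_j)-\frac{120}{|G|}\sum_{\psi\in\Hom(G,\QQ/\ZZ)}\theta(\psi(y))\ge0\qquad(y\in G).$$
The Fourier series $\pi^2\theta(t)=\sum_{k\ge1}k^{-2}(1-\cos2\pi kt)$ and M\"obius inversion give
$$1-\cos2\pi t=\pi^2\sum_{k\ge1}\mu(k)k^{-2}\theta(kt).$$
Let $N'\le N$ be the number of $j$ for which the character $y\mapsto y_j$ of $G$ is non-trivial. By orthogonality of characters,
\begin{align*}
|G|N'-120(|G|-1)&=\pi^2\sum_{k\ge1}\frac{\mu(k)}{k^2}\sum_{y\in G}\delta(ky)\\
&=\pi^2\sum_{z\in G}\delta(z)\prod_{l\ \rm prime}\Bigl(1-\frac{\#\{y\in G:ly=z\}}{l^2}\Bigr).
\end{align*}
Every factor is non-negative because $G$ has two generators. If $|G|>4$, an element $z$ of maximal order has order at least $3$, so $\delta(z)>0$. It lies in no subgroup $lG$ with $l$ dividing $|G|$, so its coefficient is positive.
\end{proof}

By Lemma~\ref{M}(3), and since $\nu_b$ increases with $b$, we may assume that $X$ is factorial and singular. Then $M(X)\cong\Br(\widetilde X)$, and $\nu\le52$ by \eqref{N}. Intersection with $H$ identifies $H_2(\widehat X,\ZZ)/M(X)$ with $\ZZ$, and $H\cdot F_p=2$.

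Let $A$ be a quotient of $M(X)$ generated by two elements. Let $\Lambda\cong\ZZ\oplus A$ be the corresponding quotient of $H_2(\widehat X,\ZZ)$. For each node $p$ the group $\Lambda/\ZZ F_p$ has order $2|A|$ and the same odd part as $A$.

We can choose $p$ so that this group has two generators. This is automatic if $A/2A$ is cyclic. Otherwise the classes $[C_p]$ generate $A/2A\cong(\ZZ/2)^2$, so they are not all equal there. Then some $F_p=H^2-[C_p]$ is non-zero in $\Lambda/2\Lambda\cong(\ZZ/2)^3$, and we take this $p$.

Deform $X$ as in Lemma~\ref{generic} and apply Lemma~\ref{average} to the dual of $\Lambda/\ZZ F_p$. With \eqref{N} we get
\begin{equation}\label{final}
52\ge\nu\ge61-\frac{60}{|A|},
\end{equation}
where the second inequality is strict for $|A|\ge3$. Hence $|A|\le6$ and $\nu\ge\nu_{|A|}$.

It remains to show that $M(X)$ itself has two generators. If not, it maps onto $(\ZZ/l)^3$ for a prime $l$. The bound $|A|\le6$ for $A=(\ZZ/l)^2$ forces $l=2$. Consider the seven non-zero homomorphisms $a\colon M(X)\to\ZZ/2$ which factor through this quotient. Smoothing the nodes with $a(C_p)=0$ and applying \eqref{final}, we see that each $a$ is non-zero on at least $31$ curves $C_p$. Each curve is counted at most four times. So $4\nu\ge217$, which contradicts $\nu\le52$. \qed

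\section{The Barth sextic double solid}

\subsection{Nodes and planes}
Let $\tau=(1+\sqrt5)/2$. In this section $X$ is the double solid branched along the Barth sextic \cite{Ba},
$$f=4(\tau^2x^2-y^2)(\tau^2y^2-z^2)(\tau^2z^2-x^2)-\tau^3t^2(x^2+y^2+z^2-t^2)^2.$$
We use the following facts, see \cite{En} and \cite[\S3]{CPS}. The sextic has $65$ nodes and is invariant under the icosahedral group. One has $\rk\Cl(X)=14$, so $M=M(X)$ has rank $13$. There are $26$ \emph{tropes}, that is, planes on which $f$ is a square. They are the six linear factors of the first term and the twenty images of the plane $t=x+y+z$.

The binary code of this sextic, and its behaviour under partial smoothings, are described in \cite{Ca}. We need the corresponding information in characteristic zero.

For a trope $\Pi=\{\lambda=0\}$ write $f=c^2+\lambda q$. The nodes on $\Pi$ are the points $\lambda=c=q=0$. Non-degeneracy of the nodes makes this intersection transverse, so there are $15$ of them. Choose one of the two planes $P_\Pi=\{\lambda=w\mp c=0\}\subset X$. Its proper transform $\widehat P_\Pi$ has degree $\pm1$ on $C_p$ if $p\in\Pi$, and degree $0$ otherwise. The sign records the ruling of the tangent cone to which $P_\Pi$ belongs. Put
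$$v_p=(\widehat P_\Pi\cdot C_p)_\Pi\in\ZZ^{26}.$$

Let $\ell=\Pi\cap\Pi'$ for two tropes. The zeros of $c|_\ell=\pm c'|_\ell$ are singular points of the sextic. At such a point $\Pi$ and $\Pi'$ are distinct tangent planes of the tangent cone. So $\ell$ does not lie on the cone, the zero is simple, and no third trope contains $\ell$. Thus two tropes share exactly three nodes, and three tropes share at most one.

At a common node, $P_\Pi$ and $P_{\Pi'}$ belong to opposite rulings exactly when they contain the same lift of $\ell$. Hence the sign $\Xi_{\Pi\Pi'}=(v_p)_\Pi(v_p)_{\Pi'}$ is the same at the three common nodes. With $\Xi_{\Pi\Pi}=0$ we obtain
$$\sum_pv_pv_p^{\,t}=15I+3\Xi.$$

\begin{lemma}\label{vectors}
The map $[C_p]\mapsto v_p$ is injective on $M\otimes\QQ$. Up to signs, the $v_p$ are $15$ vectors $a_i,b_i,c_i$ $(i\in\ZZ/5)$, subject only to $\sum a_i=\sum b_i=\sum c_i$, and the $50$ vectors
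\begin{equation}\label{circle}
\frac15\sum_{t=-2}^2t\,(a_{i+\lambda t}+b_{j+\lambda t}+c_{k+\lambda t}),\qquad i+j+k=0,\quad\lambda\in\{1,2\}.
\end{equation}
\end{lemma}

\begin{proof}
The $v_p$ span a space of dimension at most $13$, so $\Xi$ has the eigenvalue $-5$ at least $13$ times. Since $\operatorname{tr}\Xi=0$ and $\operatorname{tr}\Xi^2=650$, the other $13$ eigenvalues have sum $65$ and sum of squares $325$. They are therefore all equal to $5$. Thus $\Xi^2=25I$, and the $v_p$ span the $13$-dimensional eigenspace $\{\Xi v=5v\}$. This proves the injectivity.

The equation $\Xi v_p=5v_p$, read at a non-zero entry, shows that a non-zero $v_p$ has exactly six non-zero entries. As $26\cdot15=65\cdot6$, no $v_p$ is zero.

Let $\infty$ be a trope fixed by a rotation of order five. Choose the planes so that $\Xi_{\infty\Pi}=1$ for all $\Pi\ne\infty$. Call the other $25$ tropes \emph{cells}, and call the $15$ nodes on $\infty$ \emph{lines}. Up to sign, the vector of a line has entries $1$ at $\infty$ and at its five cells. Each cell is on three lines, and two cells are on at most one.

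The equation $(\Xi^2)_{\infty\Pi}=0$ shows that a cell $\Pi$ has $\Xi_{\Pi\Pi'}=1$ for exactly $12$ cells $\Pi'$. These must be the $12$ cells collinear with it. The equation $\Xi v=5v$ then shows that a cell outside a line is collinear with exactly two cells of that line. So exactly one line through the cell is disjoint from the given line.

The lines therefore form three parallel classes of five: the rows, columns and symbols of a Latin square of order five. There are two such configurations, with automorphism groups of orders $600$ and $72$, and the first is the table of $\ZZ/5$ \cite[III.1]{CD}. The rotation excludes the second. Hence the cells are the triples $(i,j,k)\in(\ZZ/5)^3$ with $i+j+k=0$, and each line $a_i$, $b_j$, $c_k$ is given by fixing one coordinate.

Let $v$ be one of the other $50$ vectors. From $(\Xi v)_\infty=0$ it has three entries $1$ and three entries $-1$. Cells with equal signs are collinear, and cells with opposite signs are not. The three positive cells are not on one line, since three tropes share at most one node. After a translation they are therefore the permutations of $\lambda(2,2,1)$ for some $\lambda\ne0$.

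The cells collinear with none of these three are $(0,0,0)$ and the permutations of $-\lambda(2,2,1)$. The cell $(0,0,0)$ is collinear with none of the latter, so the latter are the negative cells. This is the vector \eqref{circle}, whose entry at $(i,j,k)+\lambda(t_1,t_2,t_3)$ is $(t_1+t_2+t_3)/5$ for $-2\le t_1,t_2,t_3\le2$. Replacing $\lambda$ by $-\lambda$ changes only the sign.

The $50$ vectors have distinct supports, so all vectors \eqref{circle} occur. Finally the $15$ lines span a space of dimension $13$, so the two evident relations are the only ones.
\end{proof}

\subsection{Partial smoothings of the Barth sextic}

\begin{theorem}\label{exist}
Let $A$ be a finite abelian group. There is a factorial nodal sextic double solid with $\nu$ nodes whose resolution has Brauer group $A$ if and only if
$$|A|\le6\qquad\text{and}\qquad\nu_{|A|}\le\nu\le52.$$
\end{theorem}

\begin{proof}
Necessity is Theorem~\ref{bound}. Choose the small resolution so that the signs are as in Lemma~\ref{vectors}. Let $\phi_\pm$ be the linear form on $M\otimes\QQ$ equal to $5$ on $a_0,b_0,c_{\pm1}$ and to $0$ on the other twelve lines. Its value on \eqref{circle} is $t_1+t_2+t_3^\pm$, where the integers $t_1,t_2,t_3^\pm\in[-2,2]$ are determined by
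$$i+\lambda t_1\equiv0,\qquad j+\lambda t_2\equiv0,\qquad k+\lambda t_3^\pm\equiv\pm1\pmod5.$$
The triple $(t_1,t_2,t_3^+)$ runs through all triples with sum $\equiv1$ for $\lambda=1$, and all triples with sum $\equiv3$ for $\lambda=2$. Reading off the coefficients of $(u^{-2}+\dots+u^2)^3$, we find the values of $\phi_+$ on the $65$ nodes:
$$
\begin{array}{c|ccccccc}
\text{value}&0&1&-2&3&-4&5&6\\ \hline
\text{nodes}&12&18&15&10&6&3&1
\end{array}
$$

Let $M_0$ be the quotient of $M$ by the twelve curves of value $0$. It has rank one, so $\phi_+\colon M_0\to\ZZ$ is onto with finite kernel. Smoothing these twelve nodes and the node of value $6$ gives a Brauer group whose order is six times the order of this kernel. By Theorem~\ref{bound} the kernel is trivial.

Let $1\le b\le6$. Smooth the twelve nodes, one node of value $\pm b$, and any further set of nodes with values divisible by $b$. By Lemma~\ref{M} the result is factorial with group $\ZZ/b$. The table shows that exactly $\nu_b$ nodes have values not divisible by $b$. So every $\nu$ from $\nu_b$ to $52$ is obtained.

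For $(\ZZ/2)^2$, let $M_1$ be the quotient of $M$ by the eleven lines on which both $\phi_+$ and $\phi_-$ vanish. It has rank two and $M_1/\langle c_{-1}\rangle=M_0\cong\ZZ$, so it is free. The map $(\phi_+,\phi_-)$ takes values in
$$\Lambda=\{(u,v)\in\ZZ^2:u+v\equiv0\bmod5\}.$$
It sends $c_{-1}$ to $(0,5)$. Among its values on the vectors \eqref{circle} are the following.
\begin{itemize}
\item $(1,-1)$, $(6,4)$ and $(-4,-6)$, for $\lambda=1$ and $(t_1,t_2,t_3^+)=(0,0,1)$, $(2,2,2)$ and $(-2,-2,0)$.
\item $(-2,2)$ five times, for $\lambda=2$, $t_1+t_2=0$ and $t_3^+=-2$.
\end{itemize}
Hence $M_1\cong\Lambda$. The values $(6,4)$ and $(-2,2)$ generate $2\Lambda$, which also contains $(-4,-6)$. Smooth the eleven lines, the node $(6,4)$, one node $(-2,2)$, and any of the remaining five listed nodes with values in $2\Lambda$. This gives the group $\Lambda/2\Lambda$ for all $47\le\nu\le52$.
\end{proof}

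\begin{remark}
The introduction of the arXiv version of \cite{Ku} remarks that these double covers have no odd torsion. Theorem~\ref{exist} shows otherwise; the theorems of \cite{Ku} concern only $2$-torsion. The transfer rules out only the odd torsion fixed by the covering involution. The Lefschetz theorem does not control the rest, since for $\nu\ge27$ the branch divisor on the blown-up $\PP^3$ is not ample.
\end{remark}

\section{Other nodal Fano threefolds}

\subsection{Conic bundles}

\begin{lemma}\label{conic}
Let $X$ be birational to a conic bundle over $\PP^2$ whose class in $\Br\CC(\PP^2)$ is ramified along a curve of degree at most $8$. Then $|\Br(\widetilde X)|\le2$.
\end{lemma}

\begin{proof}
Take a standard model over a blowup of $\PP^2$ \cite{Sa}. If its discriminant is empty, $X$ is rational. If the discriminant has $c\ge1$ connected components, then $\Br(\widetilde X)=(\ZZ/2)^{c-1}$, and each component is the ramification locus of a non-zero class in $\Br\CC(\PP^2)$ \cite{AM,Z}. Such a class is ramified along a plane curve of degree at least three, because a cover of $\PP^1$ branched over at most one point is trivial. These $c$ curves have no common components, so $c\le2$.
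\end{proof}

\subsection{Projection to lower degree}

\begin{lemma}\label{project}
Let $X$ be a singular factorial nodal Fano threefold with $\Pic(X)=\ZZ K_X$ and $-K_X^3\ge4$. A general small equisingular deformation of $X$ is birational to a nodal Fano threefold $X'$ with $\Pic(X')=\ZZ K_{X'}$ and $-K_{X'}^3=-K_X^3-2$.
\end{lemma}

\begin{proof}
Put $H=-K_X$. Since $\Cl(X)=\ZZ H$, either $H$ is very ample or $X$ is a double quadric, see \cite[Theorem 6.5]{Mu} and \cite[\S4]{Pr}. Let $Z$ be the blowup of a node $p$.

We use an argument of Beauville \cite{Be1}. Let $W$ be $\widehat X$, or $\widehat Z$ if $H$ is very ample. Let $S\in|-K_W|$ be smooth, hence a K3 surface. The restriction $H^2(W,\CC)\to H^2(S,\CC)$ is injective and $H^0(\Omega_W|_S)=0$. So $H^1(\Omega_W(-S))=0$, and dually $H^2(T_W)=0$. As $H^1(\cO_S(S))=0$, the pair $(W,S)$ is unobstructed. The cokernel of
$$H^1(T_W(-\log S))\longrightarrow H^1(T_S)$$
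embeds in $H^2(\Omega_W^2)$, which has dimension $b_2(W)$. Hence the image is the whole annihilator of $\Pic(W)$. In other words, deformations of $(W,S)$ map submersively to the deformations of $S$ preserving $\Pic(W)$.

For $W=\widehat X$ this shows that a double quadric deforms equisingularly to a quartic. So we may assume that $H$ is very ample. Then $-K_Z=H-E_p$ is free and big, and it contracts exactly the lines through $p$.

Let $\ell$ be such a line. A general hyperplane section through $\ell$ has $A_1$ points at the nodes on $\ell$ and is smooth elsewhere. It therefore gives a smooth $S\in|-K_{\widehat Z}|$ containing $\ell$.

Suppose that $\ell$ passes through a second node $q$. The intersection matrix shows that $H,E_p,\ell,C_q$ are independent in $\Pic(S)$. If the line through $p$ and $q$ lay on every equisingular deformation, the last two classes would stay algebraic along a divisor in the deformation space of $(\widehat Z,S)$. This contradicts submersivity. So on a general deformation the lines through $p$ contain no other nodes.

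On a general deformation, every line $\ell$ through $p$ follows all further deformations. So $H^1(T_{\widehat Z})\to H^1(N_{\ell/\widehat Z})$ is zero. On the other hand, the composite
$$H^1(T_{\widehat Z}(-\log S))\to H^1(N_{\ell/S})\to H^1(N_{\ell/\widehat Z})$$
factors through this map. Its first arrow is onto because $\ell$ is independent of $H$ and $E_p$. Its second arrow is onto because $S\cdot\ell=0$. Hence $H^1(N_{\ell/\widehat Z})=0$, that is, $N_{\ell/\widehat Z}=\cO(-1)^2$. The lines through $p$ are thus finitely many disjoint $(-1,-1)$-curves in the smooth locus of $Z$.

There is at least one such line. Otherwise $Z$ is Fano, and smoothing the other nodes gives a smooth Fano threefold of Picard rank two with a quadric contracted to a point. By \cite{MM} it belongs to family 2.8, 2.15 or 2.23. In these families the target has index two, whereas $X$ has index one.

So the anticanonical model $X'$ of $Z$ is nodal of Picard rank one. It has index one, since the rulings of $E_p$ have anticanonical degree one.
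\end{proof}

\subsection{The general case}

\begin{theorem}\label{fano}
A finite abelian group is isomorphic to $\Tors H^3(\widetilde X,\ZZ)$ for some nodal Fano threefold $X$ if and only if its order is at most $6$.
\end{theorem}

\begin{proof}
Existence is Theorem~\ref{exist}. For the bound, Lemma~\ref{M} allows us to assume at each stage that $X$ is factorial and singular.

\medskip
{\bf Picard rank one, index one.}
If $-K_X^3=2$, then $X$ is a sextic double solid \cite[Theorem 6.5]{Mu} and Theorem~\ref{bound} applies. The other degrees follow by induction from Lemma~\ref{project}.

\medskip
{\bf Picard rank one, higher index.}
By \cite[Theorem 1.1]{Pr}, $X$ is rational, a quartic double solid, or a double Veronese cone. A quartic double solid, projected from a node, is a conic bundle with sextic discriminant, and Lemma~\ref{conic} applies.

Write a double Veronese cone as $w^2=z^3+f_2z^2+f_4z+f_6$ in $\PP(1,1,1,2,3)$, with a node $p$ at $x_1=x_2=z=w=0$. Let $Z$ be the blowup of $p$, and let $B=\cO_X(1)$. The divisor $-K_Z=2B-E_p$ has degree $6$. It is generated by $z$ and the $x_ix_j$ with $(i,j)\ne(0,0)$.

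This system projects the Veronese cone from a smooth point. So it contracts only the transform $\ell$ of the curve $x_1=x_2=0$, which is a smooth rational curve in the smooth locus of $Z$. We have $(B-E_p)\cdot\ell=-1$. Thus $x_1,x_2$ give an injection $\cO(1)^2\to N_{\ell/Z}^*$, which is an isomorphism by degrees. The anticanonical model of $Z$ is therefore a nodal Fano threefold of Picard rank one and index one, and the previous case applies.

\medskip
{\bf Higher Picard rank.}
We use induction on the rank. Let $X_t$ be a smoothing. By \cite{MM}, either $X_t$ is the blowup of a smooth Fano threefold along a curve, or it has an extremal conic bundle structure over $\PP^2$ or $\PP^1\times\PP^1$. In the latter case the discriminant has total degree at most $8$.

In a small deformation of a $\QQ$-factorial terminal Fano threefold the nef cone is constant \cite[Theorem 1.3]{dFH}. So the same face of the nef cone defines an extremal contraction $\varphi\colon X\to V$.

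In the blowup case the exceptional divisor specializes to an effective divisor $E_0$. The class $B=-K_X+E_0$ lies in the relative interior of the face, and
$$B^3>0,\qquad B^2E_0=0,\qquad BE_0K_X\ne0.$$
Hence $\varphi$ contracts a divisor $E$ onto a curve, and $E_0$ is a multiple of $E$. Since $B$ is trivial on the fibres, $E_0=E$ and $B=-\varphi^*K_V$. By Subsection~\ref{mori}, $V$ is a nodal Fano threefold of smaller Picard rank.

In the conic bundle case, intersection numbers show that $\varphi$ is a conic bundle. Its base is a smooth rational surface with the same Picard lattice and nef cone as before, so it is $\PP^2$ or $\PP^1\times\PP^1$. The discriminant has the same class $-4K_V-\varphi_*K_X^2$ as for $X_t$. After projecting $\PP^1\times\PP^1$ to $\PP^2$ from a general point if necessary, we conclude by Lemma~\ref{conic}.
\end{proof}

\begin{remark}
The arguments above leave two questions open.

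\medskip
{\bf Question 1.} What is the largest number of nodes on a non-factorial sextic double solid with a given non-zero Brauer group?

\medskip
{\bf Question 2.} Does Theorem~\ref{fano} hold for all Fano threefolds with Gorenstein terminal singularities?
\end{remark}

\end{document}
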